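\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\bset}{\mathcal{B}}
\newcommand{\expect}[1]{\mathbf{E}\left[#1\right]}

\title{A Logarithmic Bound for Packing Strongly Connected Subgraphs\\ in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of packing strongly connected subgraphs: given a $k$-edge-connected directed graph with $n$ vertices, find many edge-disjoint strongly connected spanning subgraphs in it. Bang-Jensen and Yeo (Combinatorica 2004) conjectured that two such subgraphs exist once $k$ exceeds an absolute constant. Thomassen (1989) made the same conjecture for the weaker goal of an out-arborescence and an in-arborescence that share no edges. These statements have been proved for several special classes of graphs. For general directed graphs, the best sufficient condition known to us requires $k$ to be linear in $n$.

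In this paper we prove that $k\geq 8\log(2n)$ suffices. More generally, for every $1\leq \ell\leq k$, we find $\Omega(k/(\ell+\log n))$ edge-disjoint $\ell$-edge-connected spanning subgraphs, which is optimal up to a constant factor whenever $\ell\geq\log n$. Both results follow from a sampling theorem for directed connectivity. Sampling edges independently can destroy strong connectivity even when $k=\Theta(\sqrt n)$. We show that the edges can always be grouped into bundles so that sampling the bundles independently preserves it.

As a consequence, a weighted directed graph in which every dicut has weight at least $\tau$ has an integral packing of $\Omega(\tau/\log n)$ dijoins. All packings are computed in deterministic polynomial time. We do not remove the logarithmic factor, so the two conjectures, as stated, remain open.
\end{abstract}

\tableofcontents

\section{Introduction}

A directed graph $G=(V,E)$ is \emph{$k$-edge-connected}, or \emph{$k$-arc-strong}, if at least $k$ edges leave every non-empty proper subset of $V$. For $k=1$ this is strong connectivity. A \emph{packing} of subgraphs in $G$ is a collection of spanning subgraphs, no two of which share an edge. In this paper we ask how large $k$ must be for $G$ to have a packing of two, or of many, strongly connected subgraphs. Throughout, $n$ denotes the number of vertices, and parallel edges are allowed.

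In {\bf undirected} graphs the question is well understood. By the theorem of Tutte and Nash-Williams~\cite{Tut61,NW61}, every $2t$-edge-connected graph contains $t$ edge-disjoint spanning trees. When $k$ is at least a large multiple of $\log n$, no structure is even needed: Karger~\cite{Kar99} showed that a random partition of the edges into a suitable number of classes divides every cut almost evenly. The same argument applies to {\bf Eulerian directed} graphs, in which each directed cut is exactly half of the corresponding undirected one.

In {\bf general directed} graphs, connectivity in a single direction is also well understood. Edmonds' theorem~\cite{Edm73} provides $k$ edge-disjoint spanning out-arborescences with any given root, and symmetrically $k$ edge-disjoint in-arborescences. A strongly connected subgraph has to contain an arborescence of each kind, and the two packings may overlap arbitrarily. Thomassen~\cite{Tho89} conjectured that, for some absolute constant $k$, every $k$-edge-connected directed graph contains an out-arborescence and an in-arborescence with a prescribed root that are edge-disjoint. Bang-Jensen and Yeo~\cite{BJY04} made the stronger conjecture that, for some absolute constant $k$, the edges of every such graph can be partitioned into two strongly connected spanning subgraphs. Deciding whether a given graph has either structure is NP-complete (see~\cite{BJ91,BJY04}).

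Progress on these conjectures has come from restricting the graph. The conjecture of Bang-Jensen and Yeo holds for semicomplete graphs~\cite{BJY04}, locally semicomplete graphs~\cite{BJH12} and semicomplete compositions~\cite{BGY20}. Edge-disjoint out- and in-arborescences are also known to exist in $2$-edge-connected graphs of independence number at most two, for some choice of the roots~\cite{BBHY22}. For general graphs, the only bound that we are aware of is linear in $n$. It follows from Edmonds' theorem that any $k$ ordered pairs of vertices in a $k$-edge-connected graph can be joined by edge-disjoint paths~\cite{Shi79}, so $k\geq 2n$ is enough to route two cycles through all the vertices.

The main obstacle is that a directed graph can have exponentially many minimum cuts. The union bound behind Karger's theorem is therefore unavailable, and its conclusion is false. Appendix~\ref{sec: example} gives a $\Theta(\sqrt n)$-edge-connected graph in which a random half of the edges is almost never strongly connected.

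In this paper we lower the sufficient connectivity from linear to logarithmic, in all directed graphs. We also determine, up to a constant factor, how many edge-disjoint $\ell$-edge-connected subgraphs are guaranteed by $k$-edge-connectivity, for all $\ell\geq\log n$.

\paragraph{Packing dijoins.}
A \emph{dicut} is the set of edges leaving a non-empty proper vertex subset that no edge enters. A \emph{dijoin} is a set of edges that intersects every dicut. Woodall~\cite{Woo78} conjectured that, if every dicut has at least $\tau$ edges, then there are $\tau$ disjoint dijoins. Cornu\'ejols, Liu and Ravi~\cite{CLR25} proved that there are $\floor{\tau/6}$. Edmonds and Giles~\cite{EG77} conjectured the weighted version, in which edge $e$ may be used $w(e)\geq 0$ times and $\tau$ is the smallest weight of a dicut. Schrijver~\cite{Sch80} disproved it using edges of weight zero. To our knowledge, it is open whether any constant value of $\tau$ guarantees two dijoins in the weighted setting. This question is known to be closely tied to the conjecture of Bang-Jensen and Yeo (see~\cite{CLR25}), and our bounds carry over to it.

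\paragraph{Other related work.}
Mader~\cite{Mad81} proved that any two vertices of a $k$-edge-connected directed graph are joined by a path whose removal lowers the connectivity by at most one. Our proof relies on the two theorems behind his inductive construction of such graphs~\cite{Mad74,Mad82}. Splitting off has been used to pack arborescences of a single orientation, for example in~\cite{BHKP08}. Recently, Fleischmann et al.~\cite{FLSW26} showed how to sample an arborescence with small edge marginals in almost-linear time. Small marginals do not by themselves ensure that the remaining edges are strongly connected. The book~\cite{BJG09} gives further background on the two conjectures.

\subsection{Our Results and Techniques}

Our main result is the following.

\begin{theorem}\label{thm: two}
There is a deterministic polynomial-time algorithm that, given a $k$-edge-connected directed $n$-vertex graph $G$ with $k\geq 8\log(2n)$, partitions $E(G)$ into two sets, each of which forms a strongly connected spanning subgraph of $G$.
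\end{theorem}

In particular, for any two vertices $s$ and $t$, such a graph contains an out-arborescence rooted at $s$ and an in-arborescence rooted at $t$ that are edge-disjoint. We emphasize that the conjectures of Thomassen and of Bang-Jensen and Yeo ask for a constant in place of $8\log(2n)$, and that we do not achieve this. Our second result deals with larger packings.

\begin{theorem}\label{thm: many}
There is a deterministic polynomial-time algorithm that, given a $k$-edge-connected directed $n$-vertex graph $G$ and an integer $1\leq\ell\leq k$, computes at least
\[\frac{k}{64(\ell+\log n)}\]
edge-disjoint $\ell$-edge-connected spanning subgraphs of $G$.
\end{theorem}

A graph that has a cut with exactly $k$ edges contains at most $k/\ell$ such subgraphs. Hence Theorem~\ref{thm: many} is optimal to within a factor of $128$ when $\ell\geq\log n$. For $\ell=1$, it gives an $O(\log n)$-approximation for the maximum packing of strongly connected subgraphs. Our last result is an application to dijoins.

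\begin{theorem}\label{thm: dijoins}
There is a deterministic algorithm whose input is a directed $n$-vertex and $m$-edge graph $D$ with integral weights $0\leq w(e)\leq W$ on its edges, such that $D$ has a dicut. Let $\tau$ be the smallest weight of a dicut. The algorithm computes a multiset of at least $\frac{\tau}{128\log(2n)}$ dijoins, such that every edge $e$ lies in at most $w(e)$ of them. The multiset is given by listing dijoins with their multiplicities, and the running time is polynomial in $n$, $m$ and $\log W$.
\end{theorem}

We next outline the proof of Theorem~\ref{thm: two}. The same construction yields the other two theorems.

\subsection*{Two Strongly Connected Subgraphs: Proof of Theorem~\ref{thm: two}}

\paragraph{Committing gradually.}
Our plan loosely resembles the strategy that Chuzhoy, Mosenzon and Trabelsi~\cite{CMT26} developed for minimum vertex-cut in unweighted directed graphs. They commit to their terminals gradually, passing at each stage to a smaller graph that still represents the relevant cuts. They also use \emph{anti-terminals}, and show that a set that is closed under reachability cannot be large while avoiding all of them. The union bound in that argument ranges over short descriptions of such sets, rather than over all cuts.

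We borrow their terminology, but none of their lemmas. Every vertex is a terminal, and we process the terminals one at a time, maintaining a $k$-edge-connected graph on those that remain. During this process we do not assign any edge to either of the two subgraphs. We only gather the edges into \emph{bundles}, and the bundles are colored red or blue at the very end. For a terminal $u$, the role of the anti-terminals is played by the terminals that are processed after $u$. We ensure that many different bundles lead from $u$ to one of its anti-terminals, and from one of its anti-terminals to $u$. If, for every $u$, these bundles include both colors, then no non-empty proper subset of the vertices is closed in either color. The union bound then involves only $2(n-1)$ events. Unlike in~\cite{CMT26}, the anti-terminals are not sampled, and the smaller graphs are obtained by splitting off rather than by minimum cut computations.

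\paragraph{A first attempt.}
Mader's theorems provide the smaller graphs. After discarding redundant edges, some vertex $v$ has exactly $k$ incoming and $k$ outgoing edges. These can be paired, and each pair replaced by a single edge that bypasses $v$, without losing connectivity. Every edge of the current graph thus stands for a trail of $G$, which we call its \emph{route}. It is natural to turn a route into a bundle when its edge is discarded. Right after $u$ is processed, it lies on $k$ routes, all of whose endpoints are anti-terminals of $u$. Unfortunately, later steps concatenate routes, and all $k$ of them may end up in the same bundle.

\paragraph{Cutting off cycles.}
Suppose that we are about to concatenate a route $P$ entering $v$ with a route $Q$ leaving $v$, and that both contain an earlier terminal $u$. Then the concatenation intersects itself. We may cut out a closed trail through $v$, make it a bundle, and use the remainder as the new route. The closed trail contains the anti-terminal $v$ of $u$, so it is a useful bundle for $u$. Moreover, it can be chosen to contain \emph{all} terminals that are common to $P$ and $Q$. The only terminal that is harmed is $v$, which no longer lies on the new route.

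We are therefore choosing between $v$ and the set of all earlier common terminals, no matter how large this set is. If we decided by a fair coin, then $v$ would keep about half of its $k$ routes, and each earlier terminal would gain a bundle in about half of the steps in which two of its routes are merged. In expectation, every terminal would finish with $\Omega(k)$ useful bundles. An exponential potential function, in the style of Erd\H{o}s and Selfridge~\cite{ES73}, achieves this for all terminals simultaneously and deterministically, up to an additive $\log n$.

\paragraph{Organization.}
Section~\ref{sec: prelims} contains notation and the theorems of Mader that we use. In Section~\ref{sec: bundles} we state our main technical theorem, and derive Theorems~\ref{thm: two} and~\ref{thm: many} from it. The technical theorem is proved in Section~\ref{sec: construction}, and Theorem~\ref{thm: dijoins} is proved in Section~\ref{sec: dijoins}.

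\section{Preliminaries}\label{sec: prelims}

Logarithms have base $2$. Graphs are directed, and may have parallel edges and loops. The input graph always has $n\geq 2$ vertices, and $k\geq 1$ is an integer. Except in Theorem~\ref{thm: dijoins}, parallel edges are listed separately in the input.

\subsection{Graph-Theoretic Notation}

For a graph $H$ and a set $S\subseteq V(H)$, we write $\delta^+_H(S)$ for the set of edges from $S$ to $V(H)\setminus S$, and $\delta^-_H(S)$ for the set of edges in the opposite direction. Thus $H$ is $k$-edge-connected if $|\delta^+_H(S)|\geq k$ for all $\emptyset\neq S\subsetneq V(H)$. A graph with one vertex is $k$-edge-connected for every $k$. We say that $H$ is \emph{minimally} $k$-edge-connected if it is $k$-edge-connected, and deleting any edge destroys this property. Such a graph has no loops.

A \emph{trail} is a directed walk with at least one edge in which no edge is repeated. Vertices may be repeated. A vertex is an \emph{inner vertex} of a trail if it appears at a position other than the first and the last. A trail is \emph{closed} if it ends at its first vertex. If $P$ ends at the first vertex of $Q$, then $P\circ Q$ denotes their concatenation.

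\subsection{Splitting Off}

Let $e=(x,v)$ and $f=(v,y)$ be edges with $x,y\neq v$. To \emph{split off} the pair $(e,f)$ is to delete both edges and insert a new edge $(x,y)$, which is a loop if $x=y$. We use the following two theorems, both of which allow parallel edges (see also~\cite{BJG09}).

\begin{theorem}[Mader~\cite{Mad74}]\label{thm: degree}
Every minimally $k$-edge-connected directed graph with at least two vertices has a vertex whose in-degree and out-degree are both equal to $k$.
\end{theorem}

\begin{theorem}[Mader~\cite{Mad82}]\label{thm: split}
Let $H$ be a directed graph, and let $v$ be a vertex with no loops whose in-degree and out-degree are equal and positive. Suppose that, for all distinct $x,y\in V(H)\setminus\set{v}$, there are $k$ edge-disjoint paths from $x$ to $y$. Then there are an edge $e$ entering $v$ and an edge $f$ leaving $v$, such that the same holds after $(e,f)$ is split off.
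\end{theorem}

We combine them as follows.

\begin{corollary}\label{cor: eliminate}
There is a deterministic polynomial-time algorithm that, given a $k$-edge-connected directed graph $H$ with at least two vertices, computes:
\begin{itemize}
\item a set $F\subseteq E(H)$ that contains all loops of $H$;
\item a vertex $v$ with exactly $k$ incoming and exactly $k$ outgoing edges in $H\setminus F$; and
\item a partition of these $2k$ edges into pairs $(e_1,f_1),\ldots,(e_k,f_k)$, where $e_j$ enters $v$ and $f_j$ leaves $v$,
\end{itemize}
such that deleting $F$, splitting off all $k$ pairs, and then deleting $v$ results in a $k$-edge-connected graph.
\end{corollary}
\begin{proof}
Delete edges one at a time for as long as the graph stays $k$-edge-connected, and let $F$ be the set of deleted edges. Theorem~\ref{thm: degree} provides the vertex $v$. By Menger's theorem, the hypothesis of Theorem~\ref{thm: split} holds for $v$ in $H\setminus F$. We apply that theorem $k$ times, each time finding a suitable pair by trying all pairs and computing maximum flows. At the end $v$ is isolated, and every ordered pair of the other vertices is joined by $k$ edge-disjoint paths.
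\end{proof}

\section{Bundles and the Packing Theorems}\label{sec: bundles}

Suppose that the vertices of $G$, which we also call \emph{terminals}, are ordered as $v_1,\ldots,v_n$. The \emph{anti-terminals of $v_i$} are the vertices $v_{i+1},\ldots,v_n$.

\begin{definition}[Serving a terminal]\label{def: serve}
Let $1\leq i<n$. A set $B\subseteq E(G)$ \emph{serves} $v_i$ if the graph $(V(G),B)$ contains a path from $v_i$ to some anti-terminal of $v_i$, and also a path from some anti-terminal of $v_i$ to $v_i$. The two anti-terminals may be different.
\end{definition}

The next observation replaces the exponentially many cut conditions with $n-1$ conditions.

\begin{observation}\label{obs: cuts}
Let $\bset'$ be a collection of pairwise disjoint subsets of $E(G)$, such that, for all $1\leq i<n$, at least $\ell$ sets of $\bset'$ serve $v_i$. Then the spanning subgraph formed by the union of the sets in $\bset'$ is $\ell$-edge-connected.
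\end{observation}
\begin{proof}
Consider a set $\emptyset\neq S\subsetneq V(G)$. Assume first that $v_n\notin S$, and let $i<n$ be the largest index with $v_i\in S$. All anti-terminals of $v_i$ lie outside $S$. Each set that serves $v_i$ contains a path from $v_i$ to one of them, and therefore an edge of $\delta^+_G(S)$.

Assume now that $v_n\in S$, and let $i<n$ be the largest index with $v_i\notin S$. All anti-terminals of $v_i$ lie in $S$. Each set that serves $v_i$ contains a path from one of them to $v_i$, and so again an edge of $\delta^+_G(S)$. In both cases, since the sets are disjoint, we obtain $\ell$ distinct edges leaving $S$.
\end{proof}

Our main technical result is the following.

\begin{theorem}\label{thm: bundles}
There is a deterministic polynomial-time algorithm that, given a $k$-edge-connected directed $n$-vertex graph $G$, computes an ordering $v_1,\ldots,v_n$ of $V(G)$ and a partition $\bset$ of $E(G)$ into sets called \emph{bundles}, with the following property. If $b_i$ denotes the number of bundles that serve $v_i$, then
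\[\sum_{i=1}^{n-1}2^{-b_i}\leq (n-1)\cdot 2^{-k/8}.\]
In particular, $b_i\geq \frac k8-\log n$ for all $1\leq i<n$.
\end{theorem}

We postpone its proof to Section~\ref{sec: construction}, and first show how it implies Theorems~\ref{thm: two} and~\ref{thm: many}. For the rest of this section, fix the ordering and the partition $\bset$ that it provides.

\subsection{Completing the Proof of Theorem~\ref{thm: two}}

Color each bundle red or blue, uniformly and independently. Let $X$ be the number of pairs $(i,\gamma)$, where $1\leq i<n$ and $\gamma$ is a color, such that no bundle of color $\gamma$ serves $v_i$. Since $k\geq 8\log(2n)$,
\[\expect{X}=2\sum_{i=1}^{n-1}2^{-b_i}\leq 2(n-1)\cdot 2^{-k/8}\leq\frac{n-1}{n}<1.\]
So $X=0$ for some coloring. By Observation~\ref{obs: cuts}, both color classes of such a coloring are strongly connected.

We find the coloring by the method of conditional expectations. Given a partial coloring, the pair $(i,\gamma)$ contributes $0$ to the conditional expectation of $X$ if a bundle serving $v_i$ already has color $\gamma$. Otherwise it contributes $2^{-j}$, where $j$ is the number of uncolored bundles that serve $v_i$. We can therefore color the bundles one by one, in polynomial time, without increasing the conditional expectation.

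\subsection{A Sampling Theorem}

Theorem~\ref{thm: bundles} has the following consequence, which is a directed counterpart of the connectivity guarantee in Karger's sampling theorem.

\begin{corollary}\label{cor: sampling}
Assume that $k\geq 16\log n$, let $0<p\leq 1$, and let $\ell\geq 1$ be an integer. Select each bundle independently with probability $p$, and let $N_i$ be the number of selected bundles that serve $v_i$. Then the random variable $Y=\sum_{i=1}^{n-1}2^{\ell-1-N_i}$ satisfies
\[\expect{Y}\leq (n-1)\cdot 2^{\ell-1-pk/32}.\]
Moreover, whenever $Y<1$, the selected bundles form an $\ell$-edge-connected spanning subgraph.
\end{corollary}
\begin{proof}
For all $i<n$ we have $b_i\geq \frac k8-\log n\geq\frac k{16}$. Using $1-y\leq 2^{-y}$ for $y\geq 0$,
\[\expect{2^{-N_i}}=\left(1-\frac p2\right)^{b_i}\leq 2^{-pb_i/2}\leq 2^{-pk/32}.\]
Summing over $i$ gives the first assertion. If $Y<1$, then $N_i\geq\ell$ for all $i<n$, and Observation~\ref{obs: cuts} applies.
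\end{proof}

For example, if $pk\geq 256\log n$, then we may take $\ell=\floor{pk/64}$. By Markov's inequality, the sample is then $\floor{pk/64}$-edge-connected with probability at least $1-1/n^3$, while each edge belongs to it with probability exactly $p$.

\subsection{Completing the Proof of Theorem~\ref{thm: many}}

Let $t=\floor{\frac{k}{32(\ell+\log n)}}$. If $t=0$, then the required number of subgraphs is less than $1$, and we return $G$ itself. Assume from now on that $t\geq 1$, so that $k\geq 32\log n$.

Give each bundle one of $t$ colors, uniformly and independently. For each color $\gamma$, the bundles of that color are distributed as in Corollary~\ref{cor: sampling} with $p=1/t$. Let $Y_\gamma$ be the corresponding random variable. Since $pk/32\geq \ell+\log n$,
\[\expect{\sum_\gamma Y_\gamma}\leq t\cdot\frac{n-1}{2n}<\frac t2.\]

We again use conditional expectations. Suppose that, in a partial coloring, $j$ of the bundles serving $v_i$ have color $\gamma$, and $j'$ of them are uncolored. Then the $i$th term of $Y_\gamma$ has conditional expectation $2^{\ell-1-j}\left(1-\frac1{2t}\right)^{j'}$. We can thus compute in polynomial time a coloring with $\sum_\gamma Y_\gamma<t/2$. In this coloring, fewer than $t/2$ colors have $Y_\gamma\geq 1$. The number of the remaining colors is at least
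\[\frac{t+1}{2}>\frac{k}{64(\ell+\log n)},\]
and each of them forms an $\ell$-edge-connected spanning subgraph.

\section{Constructing the Bundles: Proof of Theorem~\ref{thm: bundles}}\label{sec: construction}

The algorithm has $n-1$ phases, followed by a final step. Phase $i$ selects and processes the terminal $v_i$.

\subsection{Routes, Credits and the Potential}

We maintain a directed graph $H$, a trail $R(e)$ in $G$ for each edge $e\in E(H)$, called the \emph{route} of $e$, and a collection $\bset$ of bundles. Initially $H=G$, the route of each edge is the edge itself, and $\bset=\emptyset$. We ensure that the following invariants hold.

\begin{enumerate}[label=(I\arabic*)]
\item\label{inv: ends} For every edge $e=(x,y)$ of $H$, the route $R(e)$ starts at $x$ and ends at $y$.
\item\label{inv: partition} The edge sets of the routes, together with the bundles in $\bset$, partition $E(G)$.
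\item\label{inv: inner} After $i$ phases, $H$ is a $k$-edge-connected graph on $V(G)\setminus\set{v_1,\ldots,v_i}$, and all inner vertices of all routes lie in $\set{v_1,\ldots,v_i}$.
\end{enumerate}

When a bundle is created, it is \emph{credited} to some of the terminals that it contains. It is never modified afterwards. For each vertex $u\in V(G)$, we keep three counters:
\begin{itemize}
\item $a(u)$ is the number of current routes that have $u$ as an inner vertex, where a route that visits $u$ several times is counted once;
\item $b(u)$ is the number of bundles that have been credited to $u$; and
\item $c(u)$ is initially $k$, and decreases by $1$ whenever a pair of edges is split off at $u$.
\end{itemize}
The \emph{weight} of $u$ and the \emph{potential} are defined as
\[\varphi(u)=\left(\frac56\right)^{a(u)}\cdot\left(\frac12\right)^{b(u)}\cdot\left(\frac{11}{12}\right)^{c(u)}
\qquad\text{and}\qquad
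\Phi=\sum_{u\in V(G)}\varphi(u).\]
At the start, $a(u)=b(u)=0$ for all $u$, and so $\Phi=n\cdot(11/12)^k$.

\subsection{Description of a Phase}

Fix $1\leq i<n$. We apply the algorithm of Corollary~\ref{cor: eliminate} to $H$, obtaining a set $F$ of edges, a vertex $v$, and pairs $(e_1,f_1),\ldots,(e_k,f_k)$. We set $v_i=v$, and perform two steps.

\paragraph{Step 1: retiring routes.}
For each edge $e\in F$, we \emph{retire} its route. That is, we delete $e$ from $H$, add the edge set of $R(e)$ to $\bset$ as a new bundle, and credit this bundle to every inner vertex of $R(e)$.

\paragraph{Step 2: processing the pairs.}
We handle the $k$ pairs one after another. Consider a pair $e_j=(x,v)$, $f_j=(v,y)$, and let $P=R(e_j)$ and $Q=R(f_j)$. These are two different routes, and neither has changed since the phase began. By Invariant~\ref{inv: inner}, all their inner vertices lie in $\set{v_1,\ldots,v_{i-1}}$. Call a vertex \emph{common} if it is an inner vertex of both $P$ and $Q$.

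We split off the pair in $H$. The routes $P$ and $Q$ cease to exist, and the route of the new edge $(x,y)$ is defined by one of the following two operations.

\begin{itemize}
\item {\bf Join.} The new route is $P\circ Q$.

\item {\bf Cut.} This operation is available only if there is a common vertex. Traverse $P$ from its start until a common vertex is met for the first time, and call this vertex $z$. Write $P=P_1\circ P_2$, where $P_1$ is the traversed part. Write $Q=Q_1\circ Q_2$, where $Q_1$ ends at an arbitrary occurrence of $z$ on $Q$. The new route is $P_1\circ Q_2$. The edge set of the closed trail $C=P_2\circ Q_1$ is added to $\bset$ as a new bundle, and it is credited to every vertex of $C$ other than $v$.
\end{itemize}

If there is no common vertex, we perform Join. Otherwise, we perform the operation that leads to the smaller value of $\Phi$, breaking ties arbitrarily. Once all $k$ pairs have been processed, $v$ is isolated in $H$, and we delete it. This ends Phase $i$.

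\paragraph{The final step.}
After $n-1$ phases, $H$ consists of a single vertex, which we name $v_n$, and possibly some loops. We retire the routes of all these loops as in Step 1, and return the ordering $v_1,\ldots,v_n$ together with $\bset$.

\subsection{Analysis}

Each operation only redistributes the edges of the routes involved in it, and gives the new route the correct endpoints. So Invariants~\ref{inv: ends} and~\ref{inv: partition} are preserved. Every inner vertex of a new route is either $v_i$, or an inner vertex of $P$ or of $Q$. Together with Corollary~\ref{cor: eliminate}, this establishes Invariant~\ref{inv: inner}. No routes remain at the end, so $\bset$ is then a partition of $E(G)$.

\begin{claim}\label{claim: credit}
If a bundle is credited to a terminal $u$, then it serves $u$.
\end{claim}
\begin{proof}
Suppose that the bundle is a route that was retired in Phase $i$, where we view the final step as Phase $n$. Then $u$ is an inner vertex of the route, so $u\in\set{v_1,\ldots,v_{i-1}}$. Both endpoints of the route belonged to $H$ at that time, so they lie in $\set{v_i,\ldots,v_n}$ and are anti-terminals of $u$. The route contains a walk from its first vertex to $u$, and a walk from $u$ to its last vertex.

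Otherwise, the bundle is a closed trail $C$ that was created by Cut in Phase $i$. Then $u$ is an inner vertex of $P$ or of $Q$, so $v_i$ is an anti-terminal of $u$. Since $C$ is closed and contains both $u$ and $v_i$, it contains walks between them in both directions.
\end{proof}

We record the properties of the Cut operation that the analysis needs.

\begin{observation}\label{obs: cut}
Suppose that Cut is applied to routes $P$ and $Q$ in Phase $i$. Then:
\begin{enumerate}[label=(\roman*)]
\item every common vertex lies on $C$;
\item every inner vertex of $P$ or of $Q$ lies on $C$, or is an inner vertex of the new route, or both; and
\item every inner vertex of the new route, and every vertex of $C$ other than $v_i$, is an inner vertex of $P$ or of $Q$. In particular, $v_i$ is not an inner vertex of the new route.
\end{enumerate}
\end{observation}
\begin{proof}
By the choice of $z$, no common vertex occurs on $P_1$ before its last position. Every common vertex occurs on $P$, so it occurs on $P_2$, and hence on $C$. This proves (i). For (ii) and (iii), note that the inner positions of $P_1\circ Q_2$, together with the positions of $C$ other than the occurrence of $v_i$, account for exactly the inner positions of $P$ and of $Q$.
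\end{proof}

The next claim is the heart of the proof.

\begin{claim}\label{claim: potential}
The potential $\Phi$ never increases.
\end{claim}
\begin{proof}
When a route is retired, each of its inner vertices $u$ has $a(u)$ decreased by $1$ and $b(u)$ increased by $1$. Its weight is multiplied by $\frac65\cdot\frac12<1$. No other weight changes.

Consider now the processing of a pair with routes $P$ and $Q$, at the vertex $v$. The counter $c(v)$ decreases by $1$. By Observation~\ref{obs: cut}(iii), the only weights that can change are those of $v$ and of the inner vertices of $P$ and $Q$. For each of these vertices, we bound the factor by which its weight is multiplied under each of the two operations.

\smallskip\noindent\emph{The vertex $v$.} Under Join, $a(v)$ increases by $1$, so the factor is $\frac{12}{11}\cdot\frac56=\frac{10}{11}$. Under Cut, $a(v)$ and $b(v)$ do not change, so the factor is $\frac{12}{11}$. The average of the two factors is $1$.

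\smallskip\noindent\emph{A vertex $u$ that is inner to exactly one of $P$ and $Q$.} Under Join, its counters do not change. Under Cut, if $u$ is an inner vertex of the new route, then $a(u)$ stays the same and $b(u)$ does not decrease. Otherwise, $u$ lies on $C$ by Observation~\ref{obs: cut}(ii), so $a(u)$ decreases by $1$ and $b(u)$ increases by $1$. In every case the factor is at most $1$.

\smallskip\noindent\emph{A common vertex $u$.} Under Join, two routes containing $u$ are replaced by one, so the factor is $\frac65$. Under Cut, $a(u)$ decreases by at most $2$, and $b(u)$ increases by $1$ by Observation~\ref{obs: cut}(i). The factor is at most $\left(\frac65\right)^2\cdot\frac12=\frac{18}{25}$. The average of the two factors is at most $\frac{24}{25}<1$.

\smallskip
If there is no common vertex, then Join increases no weight. If there is a common vertex, then, for every vertex, the average of its weights after the two operations is at most its current weight. Summing over all vertices, the same holds for $\Phi$. The algorithm chooses the better of the two operations, so $\Phi$ does not increase.
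\end{proof}

We can now finish the proof of Theorem~\ref{thm: bundles}. When the algorithm terminates, $a(u)=0$ for every vertex $u$, and $c(v_i)=0$ for all $i<n$. The counters of $v_n$ have never changed, so $\varphi(v_n)=(11/12)^k$. By Claim~\ref{claim: credit}, $b_i\geq b(v_i)$ for all $i<n$. Therefore, by Claim~\ref{claim: potential},
\[\sum_{i=1}^{n-1}2^{-b_i}\leq\sum_{i=1}^{n-1}\varphi(v_i)\leq(n-1)\cdot\left(\frac{11}{12}\right)^k\leq(n-1)\cdot 2^{-k/8}.\]
The last inequality holds because $2\cdot 11^8=428{,}717{,}762<429{,}981{,}696=12^8$.

\paragraph{Running time.}
By Invariant~\ref{inv: partition}, the number of edges of $H$ and the total length of all routes are at most $|E(G)|$. All counters are bounded by $|E(G)|$ as well, so $\Phi$ is a rational number of polynomial bit length, and it can be evaluated exactly. There are $n-1$ phases, each with one call to Corollary~\ref{cor: eliminate} and polynomially many other operations. Hence the running time is polynomial.

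\section{Packing Dijoins: Proof of Theorem~\ref{thm: dijoins}}\label{sec: dijoins}

We use the standard reduction to strong connectivity, preceded by a rounding step that keeps the instance small. The value $\tau$ can be found by maximum flow computations, after adding a reverse edge of infinite capacity for each edge of $D$. If $\tau=0$ there is nothing to do, so we assume that $\tau\geq 1$.

\paragraph{Rounding the weights.}
Let
\[q=\max\set{1,\floor{\frac{\tau}{2m}}},\qquad k=\ceil{\frac{\tau}{2q}},\qquad w'(e)=\min\set{\floor{\frac{w(e)}{q}},\,k}\ \text{ for } e\in E(D).\]
Since $\tau<2m(q+1)\leq 4mq$, we have $k\leq 2m$.

\begin{observation}\label{obs: rounding}
Every dicut of $D$ has $w'$-weight at least $k$.
\end{observation}
\begin{proof}
This is clear if the dicut contains an edge $e$ with $w'(e)=k$. Otherwise, each of its edges has $w'(e)\geq (w(e)-(q-1))/q$. As $m(q-1)\leq\tau/2$, the $w'$-weight of the dicut is at least $\tau/(2q)$. It is an integer, so it is at least $k$.
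\end{proof}

\paragraph{The graph $G$.}
The vertex set of $G$ is $V(D)$. For each edge $e=(x,y)$ of $D$, we include $w'(e)$ \emph{forward copies} $(x,y)$ and $k$ \emph{backward copies} $(y,x)$. The number of edges of $G$ is $O(m^2)$.

The graph $G$ is $k$-edge-connected. Indeed, let $\emptyset\neq S\subsetneq V(D)$. If some edge of $D$ enters $S$, then its $k$ backward copies leave $S$. Otherwise $\delta^+_D(S)$ is a dicut, and by Observation~\ref{obs: rounding} at least $k$ forward copies leave $S$.

\paragraph{Computing the dijoins.}
We apply Theorem~\ref{thm: many} to $G$ with $\ell=1$. It returns $r\geq\frac{k}{64\log(2n)}$ edge-disjoint strongly connected spanning subgraphs $G_1,\ldots,G_r$. Let $J_j$ be the set of edges of $D$ that have a forward copy in $G_j$.

If $\delta^+_D(S)$ is a dicut, then no backward copy leaves $S$. Since $G_j$ is strongly connected, it contains a forward copy that leaves $S$. Hence every set $J_j$ is a dijoin. An edge $e$ lies in at most $w'(e)\leq w(e)/q$ of these sets. We return each $J_j$ with multiplicity $q$. Every edge $e$ is then used at most $w(e)$ times, and the total number of dijoins is
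\[qr\geq\frac{qk}{64\log(2n)}\geq\frac{\tau}{128\log(2n)}.\]
This completes the proof of Theorem~\ref{thm: dijoins}.

\appendix
\section{Independent Edge Sampling Fails}\label{sec: example}

We describe a simple example that shows why the edges have to be bundled. Let $k\geq 2$. Start with two vertices $s$ and $t$, joined by $k$ internally disjoint paths from $s$ to $t$, each with $k$ edges. Add $k$ parallel edges from each vertex other than $s$ to $s$. Add also $k$ parallel edges from $t$ to each inner vertex of the paths. The resulting graph has $n=k(k-1)+2$ vertices.

This graph is $k$-edge-connected. To see this, let $S$ be a non-empty proper subset of its vertices. If $s\notin S$, then any vertex of $S$ sends $k$ edges to $s$. If $s\in S$ and $t\notin S$, then each of the $k$ paths leaves $S$. If $s,t\in S$, then $t$ sends $k$ edges to any vertex outside $S$.

A simple path from $s$ to $t$ uses no edge that enters $s$ and no edge that leaves $t$. It must therefore be one of the $k$ original paths. If every edge is retained independently with probability $1/2$, then $t$ is reachable from $s$ with probability at most $k\cdot 2^{-k}$, even though $k=\Theta(\sqrt n)$.

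\begin{thebibliography}{BBHY22}

\bibitem[BJ91]{BJ91}
J.~Bang-Jensen.
Edge-disjoint in- and out-branchings in tournaments and related path problems.
\emph{J. Combin. Theory Ser. B}, 51, 1991.

\bibitem[BBHY22]{BBHY22}
J.~Bang-Jensen, S.~Bessy, F.~Havet, and A.~Yeo.
Arc-disjoint in- and out-branchings in digraphs of independence number at most 2.
\emph{J. Graph Theory}, 100, 2022.

\bibitem[BJG09]{BJG09}
J.~Bang-Jensen and G.~Gutin.
\emph{Digraphs: Theory, Algorithms and Applications}.
Springer, second edition, 2009.

\bibitem[BGY20]{BGY20}
J.~Bang-Jensen, G.~Gutin, and A.~Yeo.
Arc-disjoint strong spanning subdigraphs of semicomplete compositions.
\emph{J. Graph Theory}, 95, 2020.

\bibitem[BJH12]{BJH12}
J.~Bang-Jensen and J.~Huang.
Decomposing locally semicomplete digraphs into strong spanning subdigraphs.
\emph{J. Combin. Theory Ser. B}, 102, 2012.

\bibitem[BJY04]{BJY04}
J.~Bang-Jensen and A.~Yeo.
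Decomposing $k$-arc-strong tournaments into strong spanning subdigraphs.
\emph{Combinatorica}, 24, 2004.

\bibitem[BHKP08]{BHKP08}
A.~Bhalgat, R.~Hariharan, T.~Kavitha, and D.~Panigrahi.
Fast edge splitting and Edmonds' arborescence construction for unweighted graphs.
In \emph{SODA}, 2008.

\bibitem[CMT26]{CMT26}
J.~Chuzhoy, R.~Mosenzon, and O.~Trabelsi.
Faster algorithms for global minimum vertex-cut in directed graphs.
In \emph{SODA}, 2026. arXiv:2512.24355.

\bibitem[CLR25]{CLR25}
G.~Cornu\'ejols, S.~Liu, and R.~Ravi.
Approximately packing dijoins via nowhere-zero flows.
\emph{Combinatorica}, 2025. Preliminary version in \emph{IPCO} 2024.

\bibitem[Edm73]{Edm73}
J.~Edmonds.
Edge-disjoint branchings.
In \emph{Combinatorial Algorithms}, Algorithmics Press, 1973.

\bibitem[EG77]{EG77}
J.~Edmonds and R.~Giles.
A min-max relation for submodular functions on graphs.
\emph{Ann. Discrete Math.}, 1, 1977.

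\bibitem[ES73]{ES73}
P.~Erd\H{o}s and J.~L. Selfridge.
On a combinatorial game.
\emph{J. Combin. Theory Ser. A}, 14, 1973.

\bibitem[FLSW26]{FLSW26}
H.~Fleischmann, J.~Li, T.~Saranurak, and B.~Wang.
Directed global minimum cut in almost-linear time.
arXiv:2610.10898, 2026.

\bibitem[Kar99]{Kar99}
D.~R. Karger.
Random sampling in cut, flow, and network design problems.
\emph{Math. Oper. Res.}, 24, 1999.

\bibitem[Mad74]{Mad74}
W.~Mader.
Ecken vom Innen- und Au{\ss}engrad $n$ in minimal $n$-fach kantenzusammenh\"angenden Digraphen.
\emph{Arch. Math.}, 25, 1974.

\bibitem[Mad81]{Mad81}
W.~Mader.
On a property of $n$-edge-connected digraphs.
\emph{Combinatorica}, 1, 1981.

\bibitem[Mad82]{Mad82}
W.~Mader.
Konstruktion aller $n$-fach kantenzusammenh\"angenden Digraphen.
\emph{European J. Combin.}, 3, 1982.

\bibitem[NW61]{NW61}
C.~St.~J.~A. Nash-Williams.
Edge-disjoint spanning trees of finite graphs.
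\emph{J. London Math. Soc.}, 36, 1961.

\bibitem[Sch80]{Sch80}
A.~Schrijver.
A counterexample to a conjecture of Edmonds and Giles.
\emph{Discrete Math.}, 32, 1980.

\bibitem[Shi79]{Shi79}
Y.~Shiloach.
Edge-disjoint branching in directed multigraphs.
\emph{Inform. Process. Lett.}, 8, 1979.

\bibitem[Tho89]{Tho89}
C.~Thomassen.
Configurations in graphs of large minimum degree, connectivity, or chromatic number.
\emph{Ann. New York Acad. Sci.}, 555, 1989.

\bibitem[Tut61]{Tut61}
W.~T. Tutte.
On the problem of decomposing a graph into $n$ connected factors.
\emph{J. London Math. Soc.}, 36, 1961.

\bibitem[Woo78]{Woo78}
D.~R. Woodall.
Menger and K\"onig systems.
In \emph{Theory and Applications of Graphs}, Lecture Notes in Mathematics 642, Springer, 1978.

\end{thebibliography}

\end{document}
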